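\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,enumerate,hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\renewcommand{\Pr}[1]{\mathbb{P}\left\{#1\right\}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\l{\lambda}
\def\s{\sigma}
\def\HS{\mathrm{HS}}
\def\one{\mathbf{1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Delocalization for arbitrary variance profiles]{Delocalization of eigenvectors for arbitrary variance profiles, and the sharp moment threshold}
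\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20}

\begin{document}

\begin{abstract}
We show that the eigenvectors of a random matrix with independent rows behave as if they were independent of each row. In particular, let the entries be independent, centered and uniformly sub-gaussian, with any variance profile whatsoever. Then with high probability every unit eigenvector $v$ with a simple eigenvalue $\l$ satisfies $|\l|\,\|v\|_\infty\le C\sqrt{\log n}$.
As an application we find how many moments delocalization requires. If the variances are bounded below, four moments give the optimal bound $O(\sqrt{\log n/n})$ for all eigenvectors. With $p\in(2,4)$ moments the bound becomes $O(n^{2/p-1}\sqrt{\log n})$, and this power of $n$ is sharp. For i.i.d.\ entries, two moments already exclude localized eigenvectors.
The method is algebraic: given all rows but one, the eigenvectors lie on a curve of degree at most $n$.
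\end{abstract}

\maketitle

\section{Introduction}

This paper proves a bound on the eigenvectors of non-Hermitian random matrices that holds for every variance profile, and uses it to locate the moment threshold for delocalization. A unit vector $v\in\C^n$ is called {\em completely delocalized} if $\|v\|_\infty\le n^{-1/2+o(1)}$. The benchmark is a matrix with independent standard Gaussian entries, whose unit eigenvectors have $\|v\|_\infty$ of order $\sqrt{\log n/n}$.

For Wigner matrices, complete delocalization goes back to Erd\H{o}s, Schlein and Yau \cite{ESY}. The first non-Hermitian result is due to Rudelson and Vershynin \cite{RV}. They obtained the bound $n^{-1/2}\log^{9/2}n$ for independent sub-gaussian entries with variances bounded below, by a geometric argument that needs no limiting spectral law. Later work has mostly relied on local laws. Alt, Erd\H{o}s and Kr\"uger \cite{AEK1,AEK2} treated profiles with comparable variances. Cipolloni and Landon \cite{CL} reached the optimal order $\sqrt{\log n/n}$ for i.i.d.\ entries with all moments finite. He \cite{He} and Alt and Timhadjelt \cite{AT} treated sparse matrices with equal variances. In all of these results the variances are of the same order and all moments are finite.

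We remove both restrictions. Our first theorem makes no assumption on the variances: they may vanish, or vary over any range, in any pattern. An {\em eigenpair} $(\l,v)$ of $G$ satisfies $Gv=\l v$, $v\ne0$, and $m(\l)=\dim\ker(G-\l I)$ is the geometric multiplicity.

\begin{theorem}[Delocalization, arbitrary variance profile]\label{thm: profile}
Let $G$ be an $n\times n$ matrix with independent entries such that $\E G_{ij}=0$ and $\|G_{ij}\|_{\psi_2}\le\s_{ij}$, where $\s_{ij}\ge0$ are arbitrary. Let $t\ge1$. With probability at least $1-n^{-t}$, every eigenpair $(\l,v)$ of $G$ satisfies
\begin{equation}\label{eq: mean value}
|\l|^2|v_i|^2\le C\big(t\log n+m(\l)\big)\sum_{j=1}^n\s_{ij}^2|v_j|^2\qquad\text{for all } i.
\end{equation}
Here $C$ is an absolute constant. In particular, if all $\s_{ij}\le1$, then
\begin{equation}\label{eq: sup}
|\l|\,\|v\|_\infty\le C\sqrt{t\log n+m(\l)}\;\|v\|_2 .
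\end{equation}
\end{theorem}

\begin{remark}[Multiplicities]
The term $m(\l)$ can usually be ignored. If the law of each entry is absolutely continuous apart from an atom at zero, then $m(\l)=1$ for all $\l\neq0$ almost surely. If no entry has an atom of mass above a fixed $\theta<1$, then all $m(\l)$ are $O(\log n)$ with high probability. Both facts are proved in Appendix~\ref{app}.
\end{remark}

\begin{remark}[Sharpness]
Suppose each row and column has $d$ entries of unit variance and the others vanish. The natural scale of the eigenvalues is then $\sqrt d$, and on that scale \eqref{eq: sup} gives $\|v\|_\infty\lesssim\sqrt{\log n/d}$. Block diagonal Gaussian matrices attain this bound for every $\log n\le d\le n$. A converse to \eqref{eq: sup} is given in Proposition~\ref{prop: converse}. There is no Hermitian analogue: a symmetric sign matrix supported on a star has an eigenpair with $|\l|\,\|v\|_\infty\asymp\sqrt n\,\|v\|_2$.
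\end{remark}

\begin{remark}[Mixing profiles]
Let $S=(\s_{ij}^2)$, $t=1$ and $m(\l)\le\log n$. Iterating \eqref{eq: mean value} gives, for a unit eigenvector,
$$
\|v\|_\infty^2\le\Big(\frac{C\log n}{|\l|^2}\Big)^k\max_{i,j}\,(S^k)_{ij},\qquad k=1,2,\ldots
$$
For instance, let $S$ be the adjacency matrix of any $d$-regular graph whose nontrivial eigenvalues are at most $d^{1-c}$ in modulus. Taking $k=\lceil \log n/(c\log d)\rceil$ gives complete delocalization for $|\l|\gtrsim\sqrt d$, as soon as $\log d\gg\log\log n$.
\end{remark}

Since $\l v_i=(Gv)_i$, inequality \eqref{eq: mean value} is what one would get if $v$ did not depend on the $i$-th row of $G$. The next theorem says that this heuristic is correct in great generality. Its main case is $M=A+G$, where $A$ is any fixed matrix and $G$ has independent rows.

\begin{theorem}[Decoupling of eigenvectors from rows]\label{thm: decoupling}
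Let $M$ and $G$ be $n\times n$ random matrices. Assume that for each $i$, the $i$-th row of $G$ is independent of the matrix obtained by deleting the $i$-th row of $M$. Let $t\ge1$. Each of the following statements holds with probability at least $1-n^{-t}$, simultaneously for all eigenpairs $(\l,v)$ of $M$ and all $i$, with $q=t\log n+m(\l)$.
\begin{enumerate}[(i)]
\item If $G'$ is an independent copy of $G$, then
$$
|(Gv)_i|\le C\big(\E_{G'}|(G'v)_i|^q\big)^{1/q}.
$$
\item If $G$ has independent centered entries with finite variances, then
$$
|(Gv)_i|\le C\sqrt q\,V+\frac{CqB}{\log(e+\sqrt q\,B/V)},
$$
where $V^2=\sum_j\E|G_{ij}|^2\,|v_j|^2$ and $B=\max_j|G_{ij}v_j|$. (If $V=0$, the right side is read as zero.)
\end{enumerate}
Here $C$ is an absolute constant.
\end{theorem}

Part (i) allows any dependence within a row, so \eqref{eq: sup} extends to matrices whose rows are independent sub-gaussian vectors. For $M=A+G$ it bounds $\|(A-\l I)v\|_\infty$ for all eigenvectors of $M$, with no condition on the rank, norm or spectral gaps of $A$. Entrywise perturbation bounds such as \cite{AFWZ,CCF} do need conditions of this kind.

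Part (ii) is a Bennett inequality for all eigenvectors at once, under two moments only. It applies at every level of sparsity.

\begin{corollary}[Sparse matrices]\label{cor: sparse}
Let $M$ have independent entries with $|M_{ij}|\le1$ and $\E|M_{ij}|\le d/n$, where $d\ge1$. With probability at least $1-1/n$, every eigenpair with $|\l|\ge1$ and $m(\l)\le\log n$ satisfies
$$
\|v\|_\infty\le Cd\sqrt{\log n}\;n^{-\frac12+\frac{C}{|\l|}}\,\|v\|_2 .
$$
\end{corollary}

For directed random graphs with arbitrary edge probabilities at most $d/n$, where $d=n^{o(1)}$, such eigenvectors are therefore completely delocalized whenever $|\l|\to\infty$. The results of \cite{AT} need no condition on multiplicities, but they require equal variances and $d$ at least a power of $\log n$.

We now return to the setting of \cite{RV}, where the variances are bounded below. Here we can treat all eigenvalues, and very little is needed from the tails.

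\begin{theorem}[Delocalization, finitely many moments]\label{thm: moments}
Let $p>2$, and let $G$ be an $n\times n$ matrix with independent entries such that $\E G_{ij}=0$, $\E|G_{ij}|^2\ge1$ and $\E|G_{ij}|^p\le K$. Let $s\ge1$. With probability at least $1-Cs^{-p}-Cn^{-c}$, all eigenvectors of $G$ satisfy
\begin{equation}\label{eq: moments}
\|v\|_\infty\le C\sqrt{\log n}\,\Big(n^{-1/2}+s\,n^{\frac2p-1}\Big)\|v\|_2 .
\end{equation}
Here $C,c>0$ depend only on $p$ and $K$.
\end{theorem}

Thus four moments give the Gaussian order $\sqrt{\log n/n}$. The next theorem covers the endpoint $p=2$ and shows that the second term in \eqref{eq: moments} is really present. Write $\Delta_n$ for the maximum of $\|v\|_\infty/\|v\|_2$ over all eigenvectors of $G$.

\begin{theorem}[Two moments]\label{thm: iid}
Let the entries of $G$ be independent copies of a fixed random variable $\xi$ with $\E\xi=0$ and $\E|\xi|^2=1$.
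\begin{enumerate}[(i)]
\item $\Delta_n\to0$ in probability.
\item If $\xi$ is real and has a bounded density, then with probability $1-o(1)$,
$$
\Delta_n\ge\frac{\max_{i,j}|G_{ij}|}{n\log^2n}.
$$
\end{enumerate}
\end{theorem}

\begin{corollary}[The moment threshold]\label{cor: threshold}
Let $\xi$ be as in Theorem~\ref{thm: iid}(ii). Then $\Delta_n=n^{-1/2+o(1)}$ in probability if and only if $\E|\xi|^p<\infty$ for all $p<4$. If $\Pr{|\xi|>x}=x^{-\alpha+o(1)}$ with $2<\alpha\le4$, then $\Delta_n=n^{2/\alpha-1+o(1)}$ in probability.
\end{corollary}

The Hermitian picture is different. For a Wigner matrix with tail index $\alpha<4$, the extreme eigenvectors concentrate on two coordinates \cite{BP}. Here the loss of delocalization is gradual, and no eigenvector localizes while the variance is finite.

\begin{remark}[Limitations]
Inequality \eqref{eq: sup} says nothing for $|\l|\lesssim\sqrt{\log n}$. It is optimal over all profiles, but not for each one; in particular it does not identify the localization length of band matrices. Unlike \cite{CL}, we work in the coordinate basis only.
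\end{remark}

\subsection{Outline of the argument}

Fix $i$ and delete the $i$-th equation from the system $Mv=zv$. For all but finitely many $z$, the remaining equations determine $v$ up to a scalar. By Cramer's rule,
$$
v=\gamma(z),\qquad\text{where $\gamma$ is a vector of polynomials of degree less than } n .
$$
The curve $\gamma$ does not depend on the $i$-th row. That row only selects which points of the curve are eigenvectors. This selection may be very unstable, so we make no attempt to follow it. We bound $(G\gamma(z))_i$ for all $z$ at once.

This costs little because the degree is small. The power $(G\gamma(z))_i^k$ is a polynomial in $z$ of degree less than $kn$. As $z$ varies, these random variables span a space of dimension at most $kn$. The Cauchy--Schwarz inequality in that space gives
$$
\E\,\sup_z\frac{|(G\gamma(z))_i|^{2k}}{\E|(G\gamma(z))_i|^{2k}}\le kn .
$$
For $k\sim\log n$, the factor $kn$ becomes a constant after taking the $2k$-th root. This is Theorem~\ref{thm: decoupling}(i). Part (ii) follows by replacing the power with an elementary symmetric polynomial, whose $L^2$ norm involves only the variances.

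Several ingredients are classical. The displayed inequality is the usual bound by a Christoffel function. Elementary symmetric polynomials were used to prove concentration in \cite{SSS,GY}. Leaving out one row is standard in entrywise perturbation theory \cite{AFWZ}, where one compares the eigenvector with a single decoupled vector rather than with a whole curve. To our knowledge, the use of the degree of this curve for delocalization is new.

Section~\ref{s: prelim} collects notation and two probabilistic tools. Section~\ref{s: dimension} carries out the dimension count, and Section~\ref{s: decoupling} deduces Theorems~\ref{thm: decoupling} and~\ref{thm: profile}. Theorem~\ref{thm: moments} is proved for large eigenvalues in Section~\ref{s: large}, and for small ones, by a separate argument, in Section~\ref{s: small}. In Section~\ref{s: iid} we use the same curve to produce eigenvectors with a large coordinate, and prove Theorem~\ref{thm: iid}. The appendix deals with multiplicities.

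\section{Notation and preliminaries}\label{s: prelim}

Throughout, $n\ge3$, and matrices and vectors may be complex. The $i$-th {\em row} of $A$ is $A_i$, and $A_iv=\sum_jA_{ij}v_j$. We write $\|A\|$ and $\|A\|_\HS$ for the operator and Hilbert--Schmidt norms, and $\|\xi\|_{\psi_2}=\sup_{q\ge1}q^{-1/2}\|\xi\|_{L^q}$. The letters $C,c$ denote positive constants. They are absolute in Sections~\ref{s: dimension} and~\ref{s: decoupling}, and elsewhere they may depend on the parameters in the hypotheses.

\begin{theorem}[Talagrand's inequality, see \cite{KR}]\label{thm: talagrand}
Let $Y_j$ be independent centered random vectors in $\C^n$. Assume that $\|Y_j\|_2\le b$, and that $\sum_j\E|\langle Y_j,x\rangle|^2\le w^2$ for all unit vectors $x$. Let $Y=\sum_jY_j$ and $u>0$. Then with probability at least $1-e^{-u}$,
$$
\|Y\|_2\le2\E\|Y\|_2+Cw\sqrt u+Cbu .
$$
\end{theorem}

Lower bounds on variances enter only through the following condition.

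\begin{assumption}\label{ass}
For some $\delta,R>0$, the random variable $\xi$ and its independent copy $\xi'$ satisfy $\Pr{1\le|\xi-\xi'|\le R}\ge\delta$.
\end{assumption}

This condition holds for the entries in Theorem~\ref{thm: moments}, with $\delta,R$ depending on $p,K$, and for those in Theorem~\ref{thm: iid}. Indeed, $\E|\xi-\xi'|^2\ge2$. Values below $1$ contribute at most $1$ to this expectation, and values above a large $R$ contribute at most $1/2$. So one can take $\delta=1/(2R^2)$. Note also that under Assumption~\ref{ass} every atom of $\xi$ has mass at most $\sqrt{1-\delta}$.

\begin{lemma}[Small ball probability]\label{lem: small ball}
Let $X$ have independent coordinates satisfying Assumption~\ref{ass}. Let $B\neq0$ be a fixed matrix, and $r=\|B\|_\HS^2/\|B\|^2$. Then
$$
\Pr{\|BX\|_2\le c\|B\|_\HS}\le2e^{-cr},\qquad c=c(\delta,R)>0.
$$
\end{lemma}

\begin{proof}
We use the following case of \cite[Theorem~2.3(ii)]{RV}. If $\epsilon$ is a vector of independent uniform signs, then for any fixed $D$ and $y$,
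\begin{equation}\label{eq: signs}
\Pr{\|D\epsilon-y\|_2<\tfrac16\|D\|_\HS}\le2\exp(-c\|D\|_\HS^2/\|D\|^2).
\end{equation}
Let $Y=X-X'$, where $X'$ is an independent copy of $X$. The square of the probability in the lemma is at most $\Pr{\|BY\|_2\le2c\|B\|_\HS}$, and $Y$ has the same law as $(\epsilon_jY_j)_j$. Put $J=\{j:1\le|Y_j|\le R\}$. By Chernoff's inequality, $\sum_{j\in J}\|Be_j\|_2^2\ge\frac\delta2\|B\|_\HS^2$ with probability at least $1-e^{-\delta r/8}$. Condition on such a $Y$ and on the signs outside $J$. Now apply \eqref{eq: signs} to the matrix $D$ with columns $Y_jBe_j$, $j\in J$, which has $\|D\|_\HS^2\ge\frac\delta2\|B\|_\HS^2$ and $\|D\|\le R\|B\|$.
\end{proof}

\section{Reducing decoupling to a dimension count}\label{s: dimension}

We measure the size of a set $\Gamma\subseteq\C^n$ by the numbers
$$
D_k(\Gamma)=\dim\Span\{v^{\otimes k}:v\in\Gamma\}.
$$
They control the supremum of a random polynomial over $\Gamma$.

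\begin{proposition}[Suprema from dimensions]\label{prop: christoffel}
Let $\Gamma\subseteq\C^n$ be fixed, and let $F$ be a random homogeneous polynomial of degree $k$ on $\C^n$. There is a random variable $Z\ge0$ with $\E Z\le D_k(\Gamma)$ such that, almost surely,
$$
|F(v)|^2\le Z\cdot\E|F(v)|^2\qquad\text{for all $v\in\Gamma$ with }\E|F(v)|^2<\infty .
$$
\end{proposition}

\begin{proof}
Discard the points of $\Gamma$ where the expectation is infinite. Choose at most $D_k(\Gamma)$ points $v_a\in\Gamma$ whose tensor powers span all $v^{\otimes k}$, $v\in\Gamma$. Each realization of $F(v)$ is a linear function of $v^{\otimes k}$. So $F(v)$ is a linear combination of the $F(v_a)$, with non-random coefficients depending on $v$.

Let $(\zeta_b)$ be an orthonormal basis of the span of the random variables $F(v_a)$ in $L^2$. Outside one null set, for all $v\in\Gamma$,
$$
F(v)=\sum_bf_b(v)\zeta_b,\qquad\text{where }\sum_b|f_b(v)|^2=\E|F(v)|^2 .
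$$
The Cauchy--Schwarz inequality gives the claim with $Z=\sum_b|\zeta_b|^2$.
\end{proof}

Now fix a matrix $M$ and an index $i$. For $z\in\C$ put
$$
K_z=\{v\in\C^n:(Mv)_j=zv_j\text{ for all }j\ne i\}.
$$
For $m\ge1$, let $\Gamma_{i,m}$ be the union of those $K_z$ whose dimension is at most $m+1$. This set does not depend on the $i$-th row of $M$.

\begin{lemma}[Eigenvectors lie on a curve of low degree]\label{lem: curve}
The set $\Gamma_{i,m}$ contains $v$ for every eigenpair $(\l,v)$ of $M$ with $m(\l)\le m$. Moreover,
$$
D_k(\Gamma_{i,m})\le2n\binom{k+m}{m}\le n\,2^{k+m+1}.
$$
\end{lemma}

\begin{proof}
The eigenspace of $\l$ is cut out of $K_\l$ by one linear equation. Hence $\dim K_\l\le m(\l)+1$, which proves the first claim.

For the second, assume $i=1$. Let $M'$ be the matrix $M$ without its first row and column, and let $h$ be the first column of $M$ without its first entry. If $z$ is not an eigenvalue of $M'$, then $K_z$ is the line spanned by
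\begin{equation}\label{eq: gamma}
\gamma(z)=\big(\det(zI-M'),\ \adj(zI-M')\,h\big).
\end{equation}
The tensor $\gamma(z)^{\otimes k}$ is a polynomial in $z$ of degree at most $k(n-1)$. So it lies in the span of its $k(n-1)+1$ coefficients, and this number is at most $n\binom{k+m}{m}$.

There are at most $n-1$ other values of $z$. Each contributes to $\Gamma_{i,m}$ at most a subspace of dimension $m+1$, and the $k$-th tensor powers of vectors in such a subspace span at most $\binom{k+m}{m}$ dimensions.
\end{proof}

\section{Proof of Theorems~\ref{thm: decoupling} and~\ref{thm: profile}}\label{s: decoupling}

We need one deterministic fact. It recovers a sum of complex numbers from the generating function of their elementary symmetric polynomials.

\begin{lemma}[From products to sums]\label{lem: product}
Let $a_1,\ldots,a_n\in\C$, $B=\max_j|a_j|$ and $r,Q>0$. Suppose that $\prod_j|1+wa_j|\le e^Q$ whenever $|w|=r$. Then
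$$
\Big|\sum_ja_j\Big|\le\frac{2eQ}{r}+\frac{2QB}{\log(e+rB)} .
$$
\end{lemma}

\begin{proof}
Let $J=\{j:r|a_j|>e\}$. Jensen's formula gives $\sum_{j\in J}\log(r|a_j|)\le Q$. The function $x/\log x$ increases on $[e,\infty)$. So if $J$ is not empty,
$$
\sum_{j\in J}|a_j|\le\frac{B}{\log(rB)}\sum_{j\in J}\log(r|a_j|)\le\frac{2QB}{\log(e+rB)} .
$$
Next let $P(w)=\prod_{j\notin J}(1+wa_j)$. On the circle $|w|=r$ the omitted factors have modulus greater than $1$. Hence $|P|\le e^Q$ on this circle, and thus inside it. Also, $P$ has no zeros in the disc $|w|<r/e$. There $g=\log P$ is holomorphic, with $g(0)=0$ and $\operatorname{Re}g\le Q$. Carath\'eodory's inequality gives $|g'(0)|\le2eQ/r$. It remains to note that $g'(0)=\sum_{j\notin J}a_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: decoupling}]
Fix $i,m\in\{1,\ldots,n\}$ and put $q=t\log n+m\ge2$. Condition on all rows of $M$ except the $i$-th. This fixes $\Gamma=\Gamma_{i,m}$ and does not change the law of $G_i$. We will show that each inequality holds for all $v\in\Gamma$ with probability at least $1-n^{-t-2}$. The theorem then follows from Lemma~\ref{lem: curve} and the union bound over $i$ and $m$.

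(i) Let $k=\lfloor q/2\rfloor$, so that $q/4\le k\le q/2$. Apply Proposition~\ref{prop: christoffel} to $F(v)=(G_iv)^k$. By Markov's inequality, with the required probability,
$$
Z\le n^{t+3}2^{k+m+1}\le e^{Cq}.
$$
Taking the $2k$-th root gives $|G_iv|\le e^{2C}\big(\E_{G'}|G'_iv|^{2k}\big)^{1/2k}$ for all $v\in\Gamma$. Since $2k\le q$, this proves (i).

(ii) For $0\le k\le n$, consider the polynomials
$$
F_k(v)=\sum_{|J|=k}\ \prod_{j\in J}G_{ij}v_j .
$$
The entries are independent and centered, so the terms of this sum are orthogonal in $L^2$. Therefore
$$
\E|F_k(v)|^2=\sum_{|J|=k}\ \prod_{j\in J}\E|G_{ij}|^2|v_j|^2\le\frac{V^{2k}}{k!}.
$$
Let $Z_k$ be the random variable that Proposition~\ref{prop: christoffel} gives for $F_k$, and put $Z=\sum_k4^{-k}Z_k$. By Lemma~\ref{lem: curve}, $\E Z\le n2^{m+2}$. So $Z\le e^{Cq}$ with the required probability. For all $v\in\Gamma$ and $w\in\C$, the Cauchy--Schwarz inequality gives
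$$
\prod_j|1+wG_{ij}v_j|=\Big|\sum_kw^kF_k(v)\Big|
\le\sum_k(4^{-k}Z_k)^{1/2}\Big(\frac{(4|w|^2V^2)^k}{k!}\Big)^{1/2}
\le Z^{1/2}e^{2|w|^2V^2}.
$$
If $V>0$, apply Lemma~\ref{lem: product} with $a_j=G_{ij}v_j$, $r=\sqrt q/V$ and $Q=Cq$. If $V=0$, then all $G_{ij}v_j$ vanish.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: profile}]
For a fixed $v$, the standard bound on sums of independent centered sub-gaussian variables gives
$\|G_i'v\|_{L^q}\le C\sqrt q\,(\sum_j\s_{ij}^2|v_j|^2)^{1/2}$.
Apply Theorem~\ref{thm: decoupling}(i) with $M=G$, and use $(Gv)_i=\l v_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: sparse}]
Apply Theorem~\ref{thm: decoupling}(ii) with $G=M-\E M$ and $t=1$, so that $\log n\le q\le2\log n$. Let $\|v\|_2=1$ and $x=\|v\|_\infty$. We have $|(\E M)_iv|\le d/\sqrt n$, $V\le\sqrt{d/n}$ and $B\le2x$. The bound in (ii) is increasing in $V$ and in $B$, so
$$
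|\l|\,x\le Cd\sqrt{\frac qn}+\frac{Cqx}{\log(e+x\sqrt{qn/d})} .
$$
If the last term is at most $|\l|x/2$, then $x\le2Cd\sqrt{q/n}$. Otherwise the logarithm is at most $2Cq/|\l|$, and then $x\le\sqrt{d/(qn)}\,e^{2Cq/|\l|}$.
\end{proof}

\section{Large eigenvalues}\label{s: large}

In this section and the next, $G$ is as in Theorem~\ref{thm: moments}, and we may assume that $n$ is large in terms of $p$ and $K$. Fix the truncation level
$$
\tau=n^\beta,\qquad\beta=\frac1{2p}+\frac14\in\Big(\frac1p,\frac12\Big),
$$
and write
\begin{equation}\label{eq: truncation}
G_{ij}\one_{\{|G_{ij}|\le\tau\}}=\bar G_{ij}+\mu_{ij},\qquad\E\bar G_{ij}=0,
\end{equation}
with non-random $\mu_{ij}$. Since $\beta(p-1)>1/2$, we have
\begin{equation}\label{eq: truncation bounds}
|\mu_{ij}|\le K\tau^{1-p}\le\frac K{\sqrt n},\qquad|\bar G_{ij}|\le2\tau,\qquad\E|\bar G_{ij}|^2\le C .
\end{equation}
Call an entry {\em heavy} if $|G_{ij}|>\tau$. The expected number of heavy entries in a row is at most $Kn^{1-p\beta}$, a negative power of $n$.

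\begin{proposition}[Large eigenvalues]\label{prop: large}
Let $\kappa>0$ and $s\ge1$. With probability at least $1-Cs^{-p}-Cn^{-c}$, the bound \eqref{eq: moments} holds for all eigenpairs with $|\l|\ge\kappa\sqrt n$. Here $C$ may also depend on $\kappa$.
\end{proposition}

\begin{proof}
{\em Step 1: a maximum principle.}
The probability that some row has $\ell$ heavy entries is at most $n(Kn^{1-p\beta})^\ell$. So with probability at least $1-1/n$, every row has at most $C$ heavy entries. By Lemma~\ref{lem: mult}, with the same probability all $m(\l)\le C\log n$. We intersect these events with the event of Theorem~\ref{thm: decoupling}(ii) for the pair of matrices $(G,\bar G)$ and $t=1$.

For a unit eigenvector we have
$$
\l v_i=\bar G_iv+\sum_j\mu_{ij}v_j+\sum_{j:\,|G_{ij}|>\tau}G_{ij}v_j .
$$
Together with \eqref{eq: truncation bounds}, this gives
$$
|\l v_i|\le C\sqrt{\log n}+C\log n\max_{j:\,|G_{ij}|\le\tau}|G_{ij}v_j|+C\max_{j:\,|G_{ij}|>\tau}|G_{ij}v_j| .
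$$
Hence, if $|\l|\ge\kappa\sqrt n$,
\begin{equation}\label{eq: max principle}
|v_i|\le\max\Big(a,\ \max_jb_{ij}|v_j|\Big)\qquad\text{for all } i,
\end{equation}
where
$$
a=C_1\sqrt{\frac{\log n}n},\qquad
b_{ij}=\frac{C_1|G_{ij}|}{\sqrt n}\times\begin{cases}\log n,&|G_{ij}|\le\tau,\\ 1,&|G_{ij}|>\tau.\end{cases}
$$

{\em Step 2: paths and cycles.}
View the independent variables $b_{ij}$ as weights of directed edges. The weight of a path or cycle is the product of the weights of its edges. For large $n$, only heavy entries can have $b_{ij}\ge1$. Thus
$$
\E b_{ij}^p\one_{\{b_{ij}\ge1\}}\le Cn^{-p/2},\qquad
\rho:=n\max_{i,j}\E b_{ij}^p\le Cn^{1-p/2}\log^pn\le\tfrac12 .
$$
By Markov's inequality, the probability that some simple cycle (loops included) has weight at least $1$ is at most $\sum_{\ell\ge1}\rho^\ell\le Cn^{-c}$.

Put $L=sn^{2/p-1/2}$. In the same way, the probability that some simple path has first edge of weight at least $1$ and total weight at least $L$ is at most
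$$
L^{-p}\cdot n^2\cdot Cn^{-p/2}\sum_{\ell\ge0}\rho^\ell\le Cs^{-p}.
$$
Assume that there is no such cycle and no such path.

{\em Step 3: following a large coordinate.}
Suppose $|v_{i_0}|=\|v\|_\infty>a$. As long as $|v_{i_k}|>a$, inequality \eqref{eq: max principle} provides an index $i_{k+1}$ with $|v_{i_k}|\le b_{i_ki_{k+1}}|v_{i_{k+1}}|$. No index can repeat, since this would produce a cycle of weight at least $1$. So we obtain a simple path that ends at an index $i_\ell$ with $|v_{i_\ell}|\le a$. Its first edge has weight at least $1$, because $|v_{i_1}|\le|v_{i_0}|$. Therefore its total weight is less than $L$, and $\|v\|_\infty\le La$.

In all cases $\|v\|_\infty\le a\max(1,L)$, which is \eqref{eq: moments}.
\end{proof}

\section{Small eigenvalues, and proof of Theorem~\ref{thm: moments}}\label{s: small}

For small $\l$ we use the columns of $G$ instead of its rows. The point is that a coordinate of a null vector is small whenever the matrix has many small singular values. This idea appears in \cite{ESY,NV}, and the induction on scales below is familiar from proofs of local laws. We only need one-sided estimates.

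For an $n'\times n$ matrix $A$ and $\eta>0$, define
$$
U(A)=(A^*A+\eta^2I)^{-1},\qquad N(A)=\eta^2\tr U(A^*).
$$
Thus $N(A)$ is a smoothed count of the singular values below $\eta$, and $\eta^2\tr U(A)=N(A)+n-n'$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq: coordinate}
|v_j|^2\le U(A)_{jj}\big(\|Av\|_2^2+\eta^2\|v\|_2^2\big).
\end{equation}
If $a$ is the $j$-th column of $A$ and $B$ consists of the other columns, the Schur complement formula gives
\begin{equation}\label{eq: schur}
\eta^2U(A)_{jj}=\frac1{1+a^*U(B^*)a}.
\end{equation}

\begin{lemma}[Many small singular values imply delocalization]\label{lem: columns}
Let $A$ be an $n'\times n$ matrix with independent entries satisfying Assumption~\ref{ass}, and let $\eta,u>0$. With probability at least $1-2ne^{-cu}$,
$$
N(A)\ge u\quad\text{implies}\quad\max_jU(A)_{jj}\le\frac C{N(A)} .
$$
\end{lemma}

\begin{proof}
Fix $j$. Since $BB^*\preceq AA^*$, we have $N(B)\ge N(A)$. So it suffices to condition on a matrix $B$ with $N(B)\ge u$. The matrix $U(B^*)^{1/2}$ has norm at most $1/\eta$, and its squared Hilbert--Schmidt norm is $N(B)/\eta^2$. By Lemma~\ref{lem: small ball}, $a^*U(B^*)a\ge cN(B)/\eta^2$ with probability at least $1-2e^{-cu}$. Substitute this into \eqref{eq: schur} and take the union bound over $j$.
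\end{proof}

\begin{proposition}[Small eigenvalues]\label{prop: small}
There is $\kappa=\kappa(p,K)\in(0,1]$ such that, with probability at least $1-Cn^{-c}$, all eigenpairs with $|\l|\le\kappa\sqrt n$ satisfy $\|v\|_\infty\le C\sqrt{\log n/n}\,\|v\|_2$.
\end{proposition}

\begin{proof}
{\em Step 1: the good event.}
Call a row {\em light} if it has no heavy entry. By Markov's inequality, at least $n/2$ rows are light with probability at least $1-Cn^{-c}$.

Let $z$ range over an $n^{-1/2}$-net of the disc $|z|\le\kappa\sqrt n$ with at most $Cn^2$ points. Let $\eta$ range over the numbers $\eta_\ell=2^{-\ell}\sqrt n\ge n^{-1/2}$, $\ell\ge0$. Put $A=G-zI$ and $N=N(A)$. Let $A^{[i]}$ be the matrix $A$ without its $i$-th row, and $U_i=U(A^{[i]})$.

Take $u=C_2\log n$ with $C_2$ large. By the union bound, with probability at least $1-1/n$ the following hold for all $z$, $\eta$ and $i$:
\begin{enumerate}[(a)]
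\item the implication in Lemma~\ref{lem: columns}, for $A$ and for $A^{[i]}$;
\item $\bar G_iU_i\bar G_i^*\le C\big(\tr U_i+u\eta^{-2}+u^2\tau^2\max_j(U_i)_{jj}\big)$.
\end{enumerate}
To get (b), condition on all rows but the $i$-th and apply Theorem~\ref{thm: talagrand} to the sum $\bar G_iU_i^{1/2}=\sum_j\bar G_{ij}\,e_j^*U_i^{1/2}$. By \eqref{eq: truncation bounds}, its expected norm is at most $C(\tr U_i)^{1/2}$, and we can take $w=C/\eta$ and $b=2\tau\max_j(U_i)_{jj}^{1/2}$.

The rest of the proof is deterministic.

{\em Step 2: a self-improving estimate.}
We claim that for small enough $\kappa$,
\begin{equation}\label{eq: improve}
N\ge u+1\quad\text{implies}\quad N\ge c_1\eta\sqrt n .
\end{equation}
Applying \eqref{eq: schur} to $A^*$ and summing over the rows, we get
\begin{equation}\label{eq: row sum}
N=\sum_{i=1}^n\frac1{1+A_iU_iA_i^*}.
\end{equation}
Suppose $N\ge u+1$. By interlacing, $N-1\le N(A^{[i]})\le N$. Hence $\tr U_i\le2N/\eta^2$, and (a) gives $\max_j(U_i)_{jj}\le C/N$.

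A light row has the form $A_i=\bar G_i+\mu_i-ze_i^*$, where $\|\mu_i\|_2\le K$. For large $n$ we have $u\tau\le\kappa\sqrt n$. So (b) yields, for each light row,
$$
A_iU_iA_i^*\le3\Big(\bar G_iU_i\bar G_i^*+\frac{K^2}{\eta^2}+|z|^2(U_i)_{ii}\Big)
\le C_3\Big(\frac N{\eta^2}+\frac{\kappa^2n}N\Big),
$$
where $C_3\ge1$ does not depend on $\kappa$. Keeping only the light rows in \eqref{eq: row sum}, we obtain
$$
N+\frac{C_3N^2}{\eta^2}+C_3\kappa^2n\ge\frac n2 .
$$
Choose $\kappa$ so that $C_3\kappa^2=1/4$. Then $N\ge n/8$ or $N\ge\eta\sqrt{n/(8C_3)}$. Since $\eta\le\sqrt n$, this proves \eqref{eq: improve}, with $c_1\le1$.

{\em Step 3: induction on scales.}
At the scale $\eta_0=\sqrt n$, a light row has $A_iU_iA_i^*\le\|A_i\|_2^2/n\le4\tau^2$. By \eqref{eq: row sum}, $N\ge n/(10\tau^2)\ge u+1$, so \eqref{eq: improve} applies.

Halving $\eta$ decreases $N$ by a factor of at most $4$. So if $N\ge c_1\eta_\ell\sqrt n$ at the scale $\eta_\ell$, then $N\ge\frac12c_1\eta_{\ell+1}\sqrt n$ at the scale $\eta_{\ell+1}$. As long as this quantity is at least $u+1$, we may apply \eqref{eq: improve} again. We thus reach a scale $\eta\asymp\log n/\sqrt n$ at which $N\ge c_1\eta\sqrt n\ge u$. At that scale, (a) gives
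$$
\eta^2\max_jU(A)_{jj}\le\frac{C\eta}{\sqrt n}\le\frac{C\log n}n .
$$
Finally, let $(\l,v)$ be an eigenpair with $|\l|\le\kappa\sqrt n$, and let $z$ be the nearest point of the net. Then $\|Av\|_2\le\eta\|v\|_2$, and \eqref{eq: coordinate} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: moments}]
Take $\kappa$ from Proposition~\ref{prop: small} and combine that proposition with Proposition~\ref{prop: large}.
\end{proof}

\section{Proof of Theorem~\ref{thm: iid} and Corollary~\ref{cor: threshold}}\label{s: iid}

We use two known results, valid for i.i.d.\ entries with mean zero and unit variance. First, the spectral radius of $G/\sqrt n$ tends to $1$ in probability \cite{BCG}. Second, by \cite{DS}, for fixed $\zeta\in\C$ and $\e>0$, with $A=G-\zeta\sqrt n\,I$ and $\eta=\e\sqrt n$, the quantity $\tr U(A^*)$ converges in probability to a number $y>0$ that satisfies
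\begin{equation}\label{eq: DS}
\frac1y=\frac{|\zeta|^2}{1+y}+(1+y)\e^2 .
\end{equation}

\subsection{Absence of localized eigenvectors}

\begin{proof}[Proof of Theorem~\ref{thm: iid}(i)]
Fix a small $\e>0$ and a finite $(\e/2)$-net of the closed unit disc. With probability $1-o(1)$, every eigenvalue of $G$ is within $\eta=\e\sqrt n$ of $\zeta\sqrt n$ for some $\zeta$ in the net.

For $|\zeta|\le1$, equation \eqref{eq: DS} gives $y(1+y)^2\ge\e^{-2}$, so $y\ge\e^{-2/3}-1$. Hence $N(A)\ge\frac12\eta^2\e^{-2/3}$ for all $\zeta$ in the net, with probability $1-o(1)$. Lemma~\ref{lem: columns} with $u=\sqrt n$, together with \eqref{eq: coordinate}, now shows that $\Delta_n^2\le C\e^{2/3}$ with probability $1-o(1)$. The constant depends only on the law of $\xi$, and $\e$ is arbitrary.
\end{proof}

\subsection{Finding an eigenvector with a large coordinate}

The next result is a converse to \eqref{eq: sup}. It assumes nothing about the other rows. The proof averages Jensen's formula, a familiar device for counting zeros of random analytic functions (see e.g.\ \cite{Sodin}).

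\begin{proposition}[Some eigenvector sees each row]\label{prop: converse}
Let all rows of $M$ except the $i$-th be fixed. Let $M_i$ have independent real entries with densities bounded by $K$, and let $s>0$. With probability at least $1-4\sqrt{Ks}$, the matrix $M$ has an eigenpair with $|\l v_i|\ge s\|v\|_2$.
\end{proposition}

\begin{proof}
Assume $i=1$, and rescale the curve \eqref{eq: gamma} to
$$
\Phi(z)=\frac1z\big(1,\ (zI-M')^{-1}h\big).
$$
This is a non-random rational function with $\Phi(\infty)=0$ and a pole at $0$. Let $\Omega$ be the subset of the Riemann sphere where $\|\Phi(z)\|_2\le1/s$. It is compact and contains a neighborhood of $\infty$. On its boundary, $\|\Phi\|_2=1/s$.

Consider $f(z)=1-M_1\Phi(z)$, and note that $f(\infty)=1$. Suppose $f(z)=0$ for some $z\in\Omega$. Then $v=\Phi(z)$ lies in $K_z$ and satisfies $M_1v=1=zv_1$. So $(z,v)$ is an eigenpair with $|zv_1|\ge s\|v\|_2$. It remains to bound the probability that $f$ has no zeros in $\Omega$.

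Let $\omega$ be the harmonic measure on $\partial\Omega$ seen from $\infty$. It is a non-random probability measure. If $f$ has no zeros in $\Omega$, then $\int\log|f|\,d\omega=\log|f(\infty)|=0$, and by convexity
\begin{equation}\label{eq: jensen}
\int|f|^{-1/2}\,d\omega\ge1 .
\end{equation}

On the other hand, for $z\in\partial\Omega$ we have $f(z)=1-s^{-1}M_1x$ with a fixed unit vector $x$. Either the real or the imaginary part of $x$ has norm at least $1/\sqrt2$. By \cite[Theorem~1.2]{RV sb}, for any real unit vector $x'$ the density of $M_1x'$ is bounded by $\sqrt2K$. So the real or the imaginary part of $f(z)$ has density at most $2Ks$, and therefore $\E|f(z)|^{-1/2}\le4\sqrt{Ks}$. By Fubini's theorem and Markov's inequality, \eqref{eq: jensen} has probability at most $4\sqrt{Ks}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: iid}(ii)]
Let $L=|G_{ki}|$ be the largest modulus of an entry. The position $(k,i)$ is almost surely unique, and $k\ne i$ with probability $1-1/n$. Put $s=(\log n)^{-1/2}$.

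For each $j$, let $\mathcal M_j$ be the event that the largest entry outside row $j$ lies in column $j$. This event has probability $1/n$ and does not depend on row $j$. By Proposition~\ref{prop: converse}, the probability that $\mathcal M_j$ holds while no eigenpair has $|\l v_j|\ge s\|v\|_2$ is at most $C\sqrt s/n$. Now sum over $j$, and recall that $\mathcal M_i$ holds when $k\ne i$. Since $|\l|\le2\sqrt n$ for all eigenvalues with probability $1-o(1)$, we conclude that with probability $1-o(1)$ some unit eigenvector satisfies
\begin{equation}\label{eq: vi}
|v_i|\ge\frac s{2\sqrt n}.
\end{equation}

If $L\le\sqrt n$, the claim follows from $\|v\|_\infty\ge n^{-1/2}$. So assume $L>\sqrt n$. Given $(k,i)$ and $L$, the other entries are independent copies of $\xi$ conditioned on $|\xi|\le L$. So the probability that row $k$ has a second entry exceeding $\sqrt n$ in modulus is at most $n\Pr{|\xi|>\sqrt n}=o(1)$.

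Define $\bar G$ and $\mu$ as in \eqref{eq: truncation}, but with $\tau=\sqrt n$. Then $|\mu_{kj}|\le n^{-1/2}$, and the $k$-th eigenvalue equation reads
$$
G_{ki}v_i=\l v_k-\bar G_kv-\sum_j\mu_{kj}v_j .
$$
We bound $\bar G_kv$ by Theorem~\ref{thm: decoupling}(ii) and Lemma~\ref{lem: mult}. With probability $1-o(1)$, this gives
$$
L|v_i|\le2\sqrt n\,\|v\|_\infty+C\sqrt{\log n}+C\sqrt n\log n\,\|v\|_\infty+1\le C'\sqrt n\log n\,\|v\|_\infty .
$$
Combining this with \eqref{eq: vi}, we get $\|v\|_\infty\ge cL/(n\log^{3/2}n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: threshold}]
The upper bounds on $\Delta_n$ follow from Theorem~\ref{thm: moments} with $s=\log n$ and $p$ close to $4$, respectively close to $\alpha$. If the tail of $\xi$ is $x^{-\alpha+o(1)}$, then $\max|G_{ij}|=n^{2/\alpha+o(1)}$ in probability, and Theorem~\ref{thm: iid}(ii) gives the matching lower bound.

Finally, suppose $\Delta_n=n^{-1/2+o(1)}$ in probability. By Theorem~\ref{thm: iid}(ii), for each $\e>0$ we have $\max|G_{ij}|\le n^{1/2+\e}$ with probability $1-o(1)$. This forces $n^2\,\Pr{|\xi|>n^{1/2+\e}}\to0$. Hence all moments of order less than $4$ are finite.
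\end{proof}

\appendix

\section{Multiplicities of eigenvalues}\label{app}

\begin{lemma}[Bounded atoms]\label{lem: mult}
Let $G$ have independent entries, none of which has an atom of mass greater than $\theta<1$. Then for every $k\ge1$,
$$
\Pr{m(\l)>k\text{ for some }\l}\le\frac{2n\theta^k}{1-\theta}.
$$
\end{lemma}

\begin{proof}
If $m(z)>k$, the first $n-k$ rows of $G-zI$ are linearly dependent. So for some $\ell\le n-k$, the $\ell$-th row of $G-zI$ lies in the span of the previous rows. Fix $\ell$ and condition on the first $\ell-1$ rows of $G$. Let $G^{(\ell)}$ denote the leading $\ell\times\ell$ block of $G$.

First suppose $z$ is an eigenvalue of $G^{(\ell-1)}$. There are fewer than $n$ such $z$, and they are already fixed. For each of them, $G_\ell$ must lie in a fixed affine subspace of dimension at most $\ell-1$. On such a subspace, some $\ell-1$ coordinates determine the rest, so this has probability at most $\theta^{n-\ell+1}$.

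For the other $z$, condition also on the first $\ell$ entries of $G_\ell$. The number $z$ must be one of the at most $n$ eigenvalues of $G^{(\ell)}$, which are now fixed. Since $G^{(\ell-1)}-zI$ is invertible, the coefficients of the linear dependence are fixed too. They prescribe the last $n-\ell$ entries of $G_\ell$, so each such $z$ contributes at most $\theta^{n-\ell}$.

Summing $2n\theta^{n-\ell}$ over $\ell\le n-k$ completes the proof.
\end{proof}

The second lemma is a classical fact about generic matrices with a given zero pattern. We include the short proof.

\begin{lemma}[Continuous entries]
Let $G$ have independent entries. Suppose the law of each entry is absolutely continuous (on $\R$ or on $\C$) apart from a possible atom at zero. Then almost surely $m(\l)=1$ for all eigenvalues $\l\ne0$.
\end{lemma}

\begin{proof}
Condition on the set of zero entries. In the space of complex matrices with this pattern, those having a nonzero eigenvalue with $m(\l)\ge2$ form a constructible set. If this set lies in a proper algebraic subset, it has probability zero. Otherwise it contains a nonempty Zariski open set. Then for some $G_0$ it contains $DG_0$ for all generic diagonal matrices $D$. This means that the diagonal of a generic $D^{-1}$ is a multiple of a point of
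$$
Y=\{x\in\C^n:\dim\ker(G_0-\diag x)\ge2\}.
$$
The polynomial $\det(G_0-\diag x)$ vanishes on $Y$ together with its gradient. It is nonzero and affine in each variable, hence square-free. So $\dim Y\le n-2$, and the cone over $Y$ has dimension at most $n-1$. This is a contradiction.
\end{proof}

\end{document}
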